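# Sparse factorizations of functions of planar M-matrices without decay assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Probing methods approximate a matrix function $f(A)$ by a sparse matrix. They require the entries of $f(A)$ to decay, and their cost grows polynomially with the decay length. We show that decay can be dispensed with if $A$ is a symmetric M-matrix with a planar graph. For a class of functions containing the inverse, fractional powers, the logarithm and $e^{-tz}$, we construct an approximation $f(A)\approx SMS^T$ in which each row of $S$ has polylogarithmically many nonzeros and $M$ is block diagonal with a nearly linear number of entries. The construction takes nearly linear time, after which any of the $n^2$ entries of $f(A)$ is available in polylogarithmic time. Accuracy and condition number enter only through their logarithms, and no regularity of the coefficients is needed. The proof rests on a crossing inequality for random spanning forests.

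**Key words.** matrix functions, sparse approximation, trace, M-matrix, planar graph, nested dissection, loop-erased walk

**AMS subject classifications.** 05C10, 15A16, 60J10, 65F50, 65F60

## 1. Introduction

Many computations with a large sparse matrix $A\in\mathbb R^{n\times n}$ call for entries of a function $f(A)$. The entries of $A^{-1}$ are the covariances of a Gaussian Markov random field, and they determine the effective resistances of a network. Those of $\exp(-tA)$ describe diffusion, and the diagonal of $\log A$ sums to the log-determinant. Since $f(A)$ is dense, one wants an approximation that can be computed and stored at a cost close to $n$, and from which entries can be read off cheaply.

### 1.1. Probing and exponential decay

The classical route is exponential decay of $[f(A)]_{ij}$ with the distance of $i$ and $j$ in the graph $G(A)$ [5, 12]. Frommer, Schimmel and Schweitzer [17] showed how decay yields error bounds for sparse approximations and trace estimates computed by probing. Stochastic probing improves the trace estimate [16], and the number of products with $f(A)$ needed for a prescribed sparsity pattern is now well understood [2, 22].

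These methods become expensive when the decay is slow. For the inverse of a positive definite matrix with condition number $\kappa$, the bounds of [17] lead to a probing distance $d\approx\sqrt\kappa\log(1/\varepsilon)$. On a two-dimensional lattice this means about $nd^2$ stored entries and $nd^3$ operations. For an unshifted Laplacian nothing is gained over a dense matrix.

### 1.2. Sparse approximation without decay

A *Stieltjes matrix* is a symmetric positive definite matrix with nonpositive off-diagonal entries, that is, a symmetric nonsingular M-matrix. Examples are shifted or grounded graph Laplacians and five-point discretizations of $-\nabla\cdot(\sigma\nabla)+q$ with $\sigma>0$ and $q\ge0$. Our main result is the following.

**Theorem 1.1.** *Let $A\in\mathbb R^{n\times n}$ be a Stieltjes matrix with planar graph and spectrum in $[1,\kappa]$. Let $f$ be analytic on $\operatorname{Re}z\ge\frac12$, real on the real axis, and satisfy $|f(z)|\le F|z|^a$ there, where $F\geq1$ and $a\ge0$ is a fixed integer. Let $\varepsilon,p\in(0,\frac12)$. A randomized algorithm using $\widetilde O(n)$ operations and $\widetilde O(1)$ values of $f$ computes, with probability at least $1-p$, matrices $S$ and $M$ such that*

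$$\|f(A)-SMS^T\|_2\le\varepsilon .$$

*Each row of $S$ has $\widetilde O(1)$ nonzeros. The matrix $M$ is symmetric and block diagonal, and its blocks have $\widetilde O(n)$ entries in total. In particular, each entry of $SMS^T$ can be evaluated with $\widetilde O(1)$ operations.*

Here $\widetilde O$ hides a fixed power of $\log(n\kappa F/(\varepsilon p))$. We count operations in exact real arithmetic. The theorem covers $z^\alpha$ for fixed real $\alpha$, $\log z$, $z\log z$, and $e^{-tz}$ uniformly in $t\ge0$. Up to logarithmic factors, its bounds for time, storage and access are optimal.

**Example 1.2.** Let $A=I_N\otimes\operatorname{tridiag}(-1,2,-1)$, viewed as a matrix on the $N\times N$ lattice with $n=N^2$. Then $n^{3/2}$ entries of $A^{-1}$ are at least $1/(N+1)$. The block coupling the left and right sides of the lattice is $I_N/(N+1)$. Thus neither small entries nor low rank between distant regions can be expected. The structure in Theorem 1.1 has to be found from the coefficients. ⋄

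The closest earlier results are of three kinds.

- Nested dissection [19] applies to all planar graphs. Selected inversion [13, 14] then gives the entries of $A^{-1}$ on the fill pattern in $O(n^{3/2})$ operations. Storing $O(n^{3/2})$ numbers gives access to arbitrary entries at cost $O(\sqrt n)$.
- Wavelets [6], hierarchical matrices [4] and operator-adapted bases [23] compress inverses of elliptic operators to nearly linear size. Their analysis needs smoothness or bounded contrast, or special classes of high-contrast coefficients [3]. For network matrices, compressibility has been observed and exploited numerically [20].
- Random projections approximate all effective resistances of any graph [24], at a cost proportional to $\varepsilon^{-2}$.

To our knowledge, no representation with the properties of Theorem 1.1 was known, even for the inverse on a square lattice with arbitrary coefficients. The theorem is a linear algebra counterpart of the almost optimal distance oracles for planar graphs [7].

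### 1.3. Outline of the paper

Section 2 proves the crossing inequality. Section 3 uses it to compress the harmonic extension from a cycle into its interior. Section 4 combines this with nested dissection to approximate $A^{-1}$, and Section 5 treats general $f$ and the trace. Section 6 concludes. Three auxiliary lemmas are proved in the appendix.

## 2. A crossing inequality

### 2.1. Branches of random spanning forests

Consider a finite Markov chain which, from every state, almost surely reaches an absorbing state. The *loop erasure* of a walk is obtained by deleting cycles in the order in which they are closed. It is a subsequence of the walk.

Wilson's algorithm builds a random forest, starting from the set of absorbing states. It visits the other states in some order, runs an independent walk from each until the current forest is met, and adds the loop erasure of this walk. The law of the forest does not depend on the order [27]. The *branch* $\gamma_u$ is the path in the forest from $u$ to an absorbing state, both ends included.

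Let $P[u,c]$ be the probability that a walk from $u$ is absorbed at $c$. Let $U=\{u_1,\dots,u_r\}$ be a set of non-absorbing states and $J$ a set of absorbing states. We write $\pi(U,J)$ for the probability that the branches $\gamma_u$, $u\in U$, are pairwise disjoint and end in $J$.

For $|J'|=r$, Fomin's identity [15, Theorem 6.1] expresses $\det P[U,J']$ as a signed sum of probabilities of tuples of walks from $u_1,\dots,u_r$ onto $J'$. The sum runs over those tuples in which each walk avoids the loop erasures of its predecessors. In Wilson's algorithm, these are exactly the tuples that produce disjoint branches ending in $J'$. Hence

$$\sum_{J'\subseteq J,\ |J'|=r}|\det P[U,J']|\le\pi(U,J).\tag{2.1}$$

The next lemma says that two families of disjoint branches pay a constant factor in probability for each pair that meets. It does not use planarity. The random selection in its proof is in the spirit of Clarkson and Shor [9].

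**Lemma 2.1.** *Take two independent forests, with branches $\gamma_u$ and $\gamma'_u$, and two sets $U,U'$ of $r$ non-absorbing states. Let $\mathcal E$ be the event that the $\gamma_u$, $u\in U$, are pairwise disjoint, the $\gamma'_{u'}$, $u'\in U'$, are pairwise disjoint, and $\gamma_u$ meets $\gamma'_{u'}$ for at least $x$ pairs $(u,u')\in U\times U'$. Then*

$$\mathbb P(\mathcal E)\le 2^{3r-x/32}.$$

*Proof.* On $\mathcal E$, mark by a fixed rule one common state $z_{uu'}$ for each pair that meets. Different pairs have different marks, because the branches within each family are disjoint. Discard the pairs whose mark is the last one on $\gamma_u$ or on $\gamma'_{u'}$. At least $x-2r$ pairs remain. For each of them, let $z_{uv'}$ be the next mark on $\gamma_u$ and $z_{vu'}$ the next mark on $\gamma'_{u'}$. Note that $v\ne u$ and $v'\ne u'$.

Choose $L\subseteq U$ and $L'\subseteq U'$ by independent fair coin tosses. Call a remaining pair *good* if

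$$u\notin L,\qquad u'\notin L',\qquad v\in L,\qquad v'\in L'.$$

This has probability $1/16$. If $g$ is the number of good pairs, Jensen's inequality gives

$$\mathbb E_{L,L'}\,2^{g/2}\ge2^{(x-2r)/32}\quad\text{on }\mathcal E.\tag{2.2}$$

Now fix $L$ and $L'$, and generate the two forests starting with $L$ and $L'$, respectively. Condition on the branches so obtained, and put $\Lambda=\bigcup_{v\in L}\gamma_v$ and $\Lambda'=\bigcup_{v'\in L'}\gamma'_{v'}$. Let $\tau,\tau'\in\{0,1,\dots,\infty\}$ be the times at which a walk first visits $\Lambda$ and $\Lambda'$. Define

$$Z=\{z:\mathbb P_z(\tau'<\tau)\le\tfrac12\},\qquad Z'=\{z:\mathbb P_z(\tau<\tau')\le\tfrac12\}.$$

The two events are disjoint, so every state lies in $Z\cup Z'$.

For a walk $X$ run until absorption, let $N(X)$ be the largest $j$ for which there are times

$$s_1\le t_1<s_2\le t_2<\dots<s_j\le t_j<\tau$$

with $X_{s_i}\in Z$ and $X_{t_i}\in\Lambda'$. Choosing these times as early as possible makes them stopping times. The strong Markov property therefore gives $\mathbb P(N(X)\ge j)\le2^{-j}$, and so

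$$\mathbb E\,2^{N(X)/2}\le1+2^{-1/2}<2.$$

Define $N'$ in the same way, with the roles of the two forests exchanged.

Continue Wilson's algorithm with independent walks $X^u$, $u\in U\setminus L$, and $Y^{u'}$, $u'\in U'\setminus L'$. On $\mathcal E$, the walk $X^u$ avoids $\Lambda$ and has loop erasure $\gamma_u$. A good pair with $z_{uu'}\in Z$ gives a segment of $\gamma_u$ from $z_{uu'}\in Z$ to the next mark $z_{uv'}\in\Lambda'$. These segments are disjoint, since $v'\in L'$ prevents $(u,v')$ from being good. Their number is thus at most $N(X^u)$. Good pairs with $z_{uu'}\in Z'$ are counted in the same way by $N'(Y^{u'})$. Consequently,

$$g\le\sum_{u\in U\setminus L}N(X^u)+\sum_{u'\in U'\setminus L'}N'(Y^{u'})\quad\text{on }\mathcal E.$$

Given $\Lambda$ and $\Lambda'$, the at most $2r$ terms are independent. Hence $\mathbb E[1_{\mathcal E}2^{g/2}]\le2^{2r}$. Averaging over $L,L'$ and comparing with (2.2) gives $\mathbb P(\mathcal E)\le2^{2r-(x-2r)/32}$, which implies the assertion. ∎

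### 2.2. Harmonic extensions in a disc

In this subsection and in Section 3, $A$ may be any nonsingular M-matrix with $\|A^{-1}\|_2\le1$ and $\|A\|_2\le\kappa$. We put $W=\operatorname{diag}(A)-A\ge0$.

Let $V$ and $C$ be disjoint sets of nodes. Assume that these nodes, and all edges joining $V$ to $V\cup C$, are drawn without crossings in a closed disc, with $C$ on its boundary. The *harmonic extension* from $C$ to $V$ is

$$H=A_{VV}^{-1}W_{VC}.$$

An *interval* is a set of consecutive nodes of $C$. For $\eta\in(0,1]$ we put

$$r=\min\Big\{n+1,\ \big\lceil2000\big(2+\log_2(\kappa\sqrt n/\eta)\big)\big\rceil\Big\}.\tag{2.3}$$

**Definition 2.2.** A family $\mathcal J$ of two or three disjoint intervals is *thick* if there is a set $U\subseteq V$ with $|U|=r$ such that

$$\|y^TH[U,J]\|_2\ge\eta\|y\|_2\quad\text{for all }y\in\mathbb R^U\text{ and all }J\in\mathcal J.$$

The same set $U$ must serve all intervals of the family. As Example 1.2 suggests, thick pairs do occur. However, they are severely restricted.

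**Theorem 2.3.** *No family of three intervals is thick. If $J_1,J_2,J_3,J_4$ are disjoint intervals in this cyclic order, then $\{J_1,J_3\}$ and $\{J_2,J_4\}$ are not both thick.*

*Proof.* If $r=n+1$, no family is thick. Otherwise suppose that the assertion fails. Let $\mathcal J,\mathcal J'$ be the two thick pairs, or two copies of the thick triple, with corresponding sets $U,U'$.

A connected subgraph meeting all intervals of $\mathcal J$ must share a node with any connected subgraph meeting all intervals of $\mathcal J'$. For the pairs, this is the Jordan curve theorem. For the triple, choose one node of each subgraph in each interval. If two of these nodes coincide, we are done. Otherwise four of the six nodes alternate between the two subgraphs, and the same theorem applies.

The vector $\xi=A^{-1}\mathbf 1$ has entries in $[1/\kappa,\sqrt n]$. Let a chain move from $u\in V$ to $v\in V\cup C$ with probability $w_{uv}\xi_v/(a_{uu}\xi_u)$. Since $A\xi>0$, these probabilities sum to less than one. The remainder leads to an additional absorbing state, and the nodes of $C$ are absorbing as well. Then $H[u,c]=\xi_uP[u,c]/\xi_c$.

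For $J\in\mathcal J$, the product of the $r$ singular values of $H[U,J]$ is at least $\eta^r$. By the Cauchy–Binet formula, it is at most the sum of the moduli of the $r\times r$ minors. Thus (2.1) gives

$$\pi(U,J)\ge\beta^r,\qquad\beta=\eta/(\kappa\sqrt n)\le1.$$

The same holds for $U'$ and $J\in\mathcal J'$.

Take an independent forest for each member of $\mathcal J$ and for each member of $\mathcal J'$. With probability at least $\beta^{6r}$, all the corresponding events occur. In that case, for each $(u,u')\in U\times U'$, the union of the branches from $u$ meets the union of the branches from $u'$. So one of the at most nine pairs of forests has at least $r^2/9$ pairs of branches that meet. Lemma 2.1 yields

$$\beta^{6r}\le9\cdot2^{3r-r^2/288}.$$

This implies $r\le288\,(7+6\log_2(1/\beta))$, contradicting (2.3). ∎

## 3. Sparse approximation of harmonic extensions

We now show that every row of $H$ is close to a combination of a few vectors from one dictionary of size $\widetilde O(|C|)$. In this section, $\widetilde O$ hides powers of $\log(n\kappa/(\eta p))$.

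Adding isolated dummy nodes to $C$, we may assume that $k=|C|=2^\ell\le2n$. Repeated halving divides $C$ into $2^j$ *dyadic intervals* of level $j$, for $j=0,\dots,\ell$.

In Section 4 we will only have an approximation $\widetilde H$ with $\|\widetilde H-H\|_2\le\eta$, and it will be too large to write down. We therefore work with sketches. Let $R=4r$, and let $\Gamma\in\mathbb R^{k\times t}$ have independent $\mathcal N(0,1/t)$ entries, independent of $\widetilde H$, where $t$ is a sufficiently large multiple of $R\log(n/p)$. For a dyadic interval $J$, put

$$h(u,J)=\widetilde H[u,J]\,\Gamma[J,:].$$

**Theorem 3.1.** *Suppose that any entry of $\widetilde H$ and any sketch $h(u,J)$ can be evaluated with $\widetilde O(1)$ operations. Then $\widetilde O(|V|+k)$ operations suffice to compute, with probability at least $1-p$, matrices $S$ and $\Phi$ with*

$$\|H-S\Phi\|_2\le33\,n^2\eta .$$

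*Each row of $S$ has $\widetilde O(1)$ nonzeros, and $\Phi$ has $\widetilde O(k)$ rows and $\widetilde O(k)$ nonzeros.*

We first record what the sketches preserve. The singular values of a $t\times m$ standard Gaussian matrix, $m\le t$, lie within $\sqrt m+s$ of $\sqrt t$ with probability at least $1-2e^{-s^2/2}$ [11]. Take a union bound over all dyadic $J$ and all $U\subseteq V$ with $|U|\le R+1$. With probability at least $1-p/2$, we obtain for all such $J,U$ and all $y$ that

$$\tfrac12\|y^T\widetilde H[U,J]\|_2\le\Big\|\sum_{u\in U}y_uh(u,J)\Big\|_2\le2\|y^T\widetilde H[U,J]\|_2.\tag{3.1}$$

We assume (3.1) from now on. Put $\delta=4\eta$. We say that $U$ *covers $u$ on $J$* if some $b\in\mathbb R^U$ satisfies

$$\|b\|_2^2+\delta^{-2}\Big\|h(u,J)-\sum_{v\in U}b_vh(v,J)\Big\|_2^2\le2r.\tag{3.2}$$

Testing this is a small least squares problem. Enlarging $U$ preserves the property, and $U$ covers its own members. The sampling argument in the next lemma follows [8, 10].

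**Lemma 3.2.** *Let $\mathcal J$ be a family of two or three disjoint dyadic intervals which is not thick, and let $X\subseteq V$. Let $U\subseteq X$ be a uniformly random subset of size $\min\{R,|X|\}$. Then the expected number of nodes of $X$ that $U$ covers on no $J\in\mathcal J$ is at most $|X|/4$.*

*Proof.* We may assume $|X|>R$. Call a member of a set *exposed* if the other members cover it on no $J\in\mathcal J$. We claim that a set of $R+1$ nodes has fewer than $r$ exposed members.

Otherwise, let $U_0$ consist of $r$ of them. They are also exposed in $U_0$. Suppose that $\|\sum_{v\in U_0}y_vh(v,J)\|_2<\delta\|y\|_2$ for some $y$ and some $J\in\mathcal J$. Scale $y$ so that $y_u=1=\max_v|y_v|$. Then $b_v=-y_v$, $v\ne u$, satisfies (3.2), which is impossible. By (3.1), it follows that

$$\|y^TH[U_0,J]\|_2\ge(\delta/2-\eta)\|y\|_2=\eta\|y\|_2$$

for all $y$ and all $J\in\mathcal J$. So $\mathcal J$ is thick, a contradiction.

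If $u$ is uniform in $X\setminus U$, then $u$ is a uniformly random member of the uniformly random set $U\cup\{u\}$. It is therefore exposed with probability less than $r/(R+1)<1/4$. ∎

The algorithm keeps, for each node $u$, a set of *active* intervals on which row $u$ has not yet been approximated. Let $\rho$ be a sufficiently large multiple of $\log(n/p)$.

**Algorithm 1.** Initially, $C$ is the only active interval of every $u\in V$. For $j=0,\dots,\ell-1$, group the nodes according to their nonempty active sets. For each group, let $\mathcal K$ be the set of halves of its active intervals, and do the following.

1. For each $\mathcal J\subseteq\mathcal K$ with two or three members, let $X$ be the group and repeat $\rho$ times: draw $U\subseteq X$ as in Lemma 3.2, and delete from $X$ all nodes that $U$ covers on some $J\in\mathcal J$.
2. For every drawn node $v$ and every $J\in\mathcal K$, append to $\Phi$ the row which equals $\widetilde H[v,J]$ on $J$ and vanishes elsewhere.
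3. For every $u$ in the group and every $J\in\mathcal K$, check whether one of the drawn sets covers $u$ on $J$. If so, enter the coefficients $b$ of one such set into row $u$ of $S$. The other intervals of $\mathcal K$ form the new active set of $u$.

Finally, append the identity matrix to $\Phi$, and enter $\widetilde H[u,c]$ into $S$ for each active interval $\{c\}$ of each $u$.

*Proof of Theorem 3.1.* If $\mathcal J$ is not thick, Lemma 3.2 shows that step 1 fails to empty $X$ with probability at most $n4^{-\rho}$. If $X$ is emptied, no new active set in this group contains $\mathcal J$.

By Theorem 2.3, induction on $j$ and a union bound, the following therefore holds with probability at least $1-p/2$. Every nonempty active set is either a single interval or a thick pair. In particular, $|\mathcal K|\le4$.

View the $m=2^j$ intervals of level $j$ as the corners of a convex polygon. By Theorem 2.3, the thick pairs are pairwise non-crossing sides or diagonals, so there are at most $2m$ of them. Thus level $j$ has at most $3m$ groups. Each group contributes $O(\rho R)$ rows to $\Phi$, with at most $k/m$ nonzeros each. Summing over the levels gives the bounds for $\Phi$.

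Each row of $S$ receives at most $4R$ entries per level, and each node causes $\widetilde O(1)$ work per level. This proves the bounds for $S$ and for the cost.

Row $u$ of $\widetilde H-S\Phi$ is supported on at most $4\ell$ disjoint intervals. By (3.1) and (3.2), its norm on each of them is at most $2\delta\sqrt{2r}$. Since $r\le2n$ and $\ell\le n$,

$$\|\widetilde H-S\Phi\|_F\le\sqrt{4\ell n}\cdot8\eta\sqrt{2r}\le32\,n^{3/2}\eta.$$

Adding $\|H-\widetilde H\|_2\le\eta$ finishes the proof. ∎

## 4. Sparse approximation of the inverse

### 4.1. The dissection formula

We use Miller's separator theorem [21]. Every planar triangulation with $N$ nodes has a simple cycle with at most $\sqrt{8N}$ nodes which leaves at most $2N/3$ nodes on either side, and such a cycle can be found in linear time.

Given a set $\Omega$ of nodes, we triangulate the subgraph it induces and let $C$ be the node set of such a cycle. Let $\Omega_1$ and $\Omega_2$ be the nodes on its two sides. The added edges serve only to find the cycle. Starting from all nodes and recursing until the sets have bounded size, we obtain a tree of *pieces* of depth $D=O(\log n)$. Pieces at equal depth are disjoint.

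Let $A$ be a Stieltjes matrix with spectrum in $[1,\kappa]$, and write $B_\Omega=A_{\Omega\Omega}^{-1}$. Block elimination gives

$$B_\Omega=\begin{bmatrix}B_{\Omega_1}&&\\&B_{\Omega_2}&\\&&0\end{bmatrix}+H_\Omega T^{-1}H_\Omega^T,\qquad H_\Omega=\begin{bmatrix}H_1\\H_2\\I\end{bmatrix},\tag{4.1}$$

where

$$H_i=B_{\Omega_i}W_{\Omega_iC},\qquad T=A_{CC}-W_{C\Omega_1}H_1-W_{C\Omega_2}H_2.$$

Each $H_i$ is a harmonic extension as in Section 2.2. The Schur complement $T$ is a Stieltjes matrix with spectrum in $[1,\kappa]$. Since $W\ge0$, its norm is its largest eigenvalue. Hence $\|W\|_2\le\kappa$ and $\|H_\Omega\|_2\le2\kappa$.

### 4.2. Computing the factorization

The next two lemmas are proved in the appendix.

**Lemma 4.1.** *Let $A$ be a Stieltjes matrix with planar graph and spectrum in $[1,\kappa]$, and let $\varepsilon\in(0,1)$. In $O(n)$ operations one can construct a Stieltjes matrix $A'$ of order at most $7n$, whose graph is planar and has maximal degree at most three, such that a principal submatrix of $(A')^{-1}$ is within $\varepsilon$ of $A^{-1}$ in the 2-norm. The spectrum of $A'$ lies in $[1/(n+1),\,74n^4\kappa^2/\varepsilon]$.*

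**Lemma 4.2.** *Let $T$ be a Stieltjes matrix of order $k$ with spectrum in $[\frac12,2\kappa]$. With $\widetilde O(k^2)$ operations one can construct, with probability at least $1-p$, a symmetric linear operator $Z$ which can be applied with $\widetilde O(k)$ operations and satisfies $\frac14T^{-1}\preceq Z\preceq4T^{-1}$.*

**Theorem 4.3.** *Theorem 1.1 holds for $f(z)=1/z$.*

*Proof.* By Lemma 4.1 and a rescaling, we may assume that the maximal degree is at most three. Put

$$\theta=2200\,n^2\kappa^4,\qquad e_j=\varepsilon\,\theta^{\,j-D-2}\quad(0\le j\le D).$$

Then $\log(1/e_0)=\widetilde O(1)$. Every randomized subroutine is run with failure probability $p/(cn)$, for a sufficiently large constant $c$.

We go through the tree from the leaves upward. For each piece $\Omega$ we construct a matrix $S_\Omega$ with $\widetilde O(1)$ nonzeros per row, and an explicit symmetric matrix $M_\Omega$ of order $\widetilde O(\sqrt{|\Omega|})$. If $\Omega$ has height $j$, they will satisfy

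$$\|B_\Omega-\widetilde B_\Omega\|_2\le e_j,\qquad\widetilde B_\Omega:=\sum_QS_QM_QS_Q^T.\tag{4.2}$$

The sum is over $\Omega$ and its descendants, and $S_Q$ is extended by zero rows outside $Q$. At a leaf we take $S_\Omega=I$ and $M_\Omega=B_\Omega$.

Let $\Omega$ have height $j\ge1$, and let $k=|C|\le\sqrt{8|\Omega|}$. We show that $S_\Omega$ and $M_\Omega$ can be obtained with $\widetilde O(|\Omega|)$ operations.

*Step 1: access to the harmonic extensions.* The matrix $\widetilde H_i=\widetilde B_{\Omega_i}W_{\Omega_iC}$ is within $\eta=\kappa e_{j-1}$ of $H_i$. Summing over $\Omega_i$ and its descendants, we have

$$\widetilde H_i=\sum_QS_QN_Q,\qquad N_Q=M_QS_Q^TW_{\Omega_iC}.$$

Column $c$ of $N_Q$ vanishes unless $c$ has a neighbor in $Q$. By the degree bound, at most $3k(D+1)$ columns remain, over all $Q$ together. Each is a combination of $\widetilde O(1)$ columns of $M_Q$. So all of them can be computed with $\widetilde O(k\sqrt{|\Omega|})=\widetilde O(|\Omega|)$ operations.

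Draw $\Gamma$ as in Section 3. For every row $\alpha$ of every $N_Q$, store the prefix sums of $N_Q[\alpha,c]\,\Gamma[c,:]$ over the remaining columns $c$, in their order along $C$. The cost is again $\widetilde O(|\Omega|)$.

A node $u$ belongs to at most $D+1$ pieces, and its row in each $S_Q$ has $\widetilde O(1)$ nonzeros. Binary search in the stored lists therefore gives any entry of $\widetilde H_i$, and any sketch $h(u,J)$, with $\widetilde O(1)$ operations.

*Step 2: compression.* Theorem 3.1 yields approximations $S_i\Phi_i$ of $H_i$. Put

$$S_\Omega=\begin{bmatrix}S_1&&\\&S_2&\\&&I\end{bmatrix},\qquad\Phi=\begin{bmatrix}\Phi_1\\\Phi_2\\I\end{bmatrix},\qquad\widehat H=S_\Omega\Phi .$$

Then $\|\widehat H-H_\Omega\|_2\le\gamma:=66\,n^2\kappa e_{j-1}$. The choice of $e_0$ ensures $n\kappa\gamma\le\frac14$.

*Step 3: the Schur complement.* Let $\widehat T$ be the symmetric part of $A_{CC}-\sum_iW_{C\Omega_i}S_i\Phi_i$, so that $\|\widehat T-T\|_2\le\kappa\gamma$. Only $3k$ rows of the $S_i$ enter this expression. Hence $\widehat T$ can be applied with $\widetilde O(k)$ operations.

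Form $\widehat T$ explicitly, and replace its positive off-diagonal entries by zero. This does not increase the error in any entry. The result $\widetilde T$ thus satisfies $\|\widetilde T-T\|_2\le k\kappa\gamma\le\frac14$, and Lemma 4.2 applies to it.

Both $\widehat T$ and $\widetilde T$ lie between $\frac34T$ and $\frac54T$. For the operator $Z$ of Lemma 4.2, the eigenvalues of $Z\widehat T$ therefore lie in $[\frac17,7]$. The Richardson operator

$$Y=\tfrac17\sum_{i=0}^{q-1}\big(I-\tfrac17Z\widehat T\big)^iZ$$

is symmetric, and $\|Y-\widehat T^{-1}\|_2\le\frac43(48/49)^q$. With $q=O(\log(1/\gamma))$ we obtain $\|Y-T^{-1}\|_2\le3\kappa\gamma$, and $Y$ can be applied with $\widetilde O(k)$ operations.

*Step 4: the new block.* Form $M_\Omega=\Phi Y\Phi^T$ column by column. There are $\widetilde O(k)$ columns, each costing $\widetilde O(k)$ operations. Using $\|\widehat H\|_2\le3\kappa$, we find

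$$\|S_\Omega M_\Omega S_\Omega^T-H_\Omega T^{-1}H_\Omega^T\|_2\le27\kappa^3\gamma+5\kappa\gamma\le32\kappa^3\gamma .$$

By (4.1), the error in (4.2) is at most $e_{j-1}+32\kappa^3\gamma\le\theta e_{j-1}=e_j$. This completes the induction.

Let $S$ consist of all $S_\Omega$ placed side by side, and let $M$ have the diagonal blocks $M_\Omega$. Each node lies in at most $D+1$ pieces, so $\sum_\Omega|\Omega|\le n(D+1)$. The bounds on cost and sparsity follow, and the error is at most $e_D\le\varepsilon$. ∎

### 4.3. Nonsymmetric matrices

Symmetry was needed only to make the construction fast. The factorization itself also exists for directed planar networks.

**Theorem 4.4.** *Let $A$ be a nonsingular M-matrix whose undirected graph is planar, with $\|A^{-1}\|_2\le1$ and $\|A\|_2\le\kappa$. For every $\varepsilon\in(0,\frac12)$ there are matrices $S,S',M$ with*

$$\|A^{-1}-SM(S')^T\|_2\le\varepsilon,$$

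*where $S$ and $S'$ have $\widetilde O(1)$ nonzeros per row and $M$ is block diagonal with $\widetilde O(n)$ entries.*

*Proof.* Formula (4.1) holds with the last term replaced by $H_\Omega T^{-1}(H'_\Omega)^T$, where $H'_\Omega$ is the extension for $A^T$. Entrywise, $0\le B_\Omega\le[A^{-1}]_{\Omega\Omega}$. Hence $\|T^{-1}\|_2\le1$, and both extensions have norm $O(\kappa)$. Apply Algorithm 1 to the exact extensions, and set $M_\Omega=\Phi T^{-1}(\Phi')^T$. Each of the $O(n)$ pieces contributes an error $O(n^2\kappa\eta)$, so it suffices to take $\eta$ to be a small multiple of $\varepsilon/(n^3\kappa)$. ∎

## 5. General matrix functions and their trace

To pass from the inverse to $f$, we need a rational approximation whose shifts preserve the Stieltjes property. Such an approximation is given by the next lemma, which is proved in the appendix.

**Lemma 5.1.** *Let $f$ be as in Theorem 1.1. There are $N=\widetilde O(1)$ shifts $s_j\in[0,2\kappa]$ and real coefficients $c_j$, with $\log(1+|c_j|)=\widetilde O(1)$, such that*

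$$\Big|f(z)-\sum_{j=1}^N\frac{c_j}{z+s_j}\Big|\le\varepsilon\quad\text{for }z\in[1,\kappa].$$

*They can be computed from $N$ values of $f$ with $\widetilde O(1)$ operations.*

*Proof of Theorem 1.1.* Apply Lemma 5.1 with accuracy $\varepsilon/2$. Each $A+s_jI$ is a Stieltjes matrix with planar graph and spectrum in $[1,3\kappa]$. By Theorem 4.3, we can approximate its inverse by $S_jM_jS_j^T$, with accuracy $\varepsilon/(2N(1+|c_j|))$ and failure probability $p/N$, at cost $\widetilde O(n)$. Now take

$$S=[S_1,\dots,S_N],\qquad M=\operatorname{diag}(c_1M_1,\dots,c_NM_N).$$

An entry of $SMS^T$ involves two rows of $S$, and hence only $\widetilde O(1)$ entries of $M$. ∎

The two tasks considered in [17] are now special cases.

**Corollary 5.2.** *Under the assumptions of Theorem 1.1, the following can be done with probability at least $1-p$.*

1. *For any set $\mathcal S$ of index pairs, the restriction of $f(A)$ to $\mathcal S$ can be computed to accuracy $\varepsilon$ in the Frobenius norm with $\widetilde O(n+|\mathcal S|)$ operations.*
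2. *The trace of $f(A)$ can be computed to absolute accuracy $\varepsilon$ with $\widetilde O(n)$ operations.*

*Proof.* Use Theorem 1.1 with accuracy $\varepsilon/n$, and evaluate the required entries. ∎

The restriction in the first part is the best Frobenius norm approximation with pattern $\mathcal S$. The pattern need not be related to the graph, and it may be chosen after the factorization has been computed.

**Corollary 5.3.** *Consider a connected planar network with $n$ nodes and conductances in $[1,w]$. After $n\cdot\operatorname{polylog}(nw/(\varepsilon p))$ operations, with probability at least $1-p$, the effective resistance between any two nodes can be evaluated to relative accuracy $\varepsilon$ with $\operatorname{polylog}(nw/(\varepsilon p))$ operations.*

*Proof.* Grounding one node gives a Stieltjes matrix with spectrum in $[n^{-2},2nw]$. Let $B$ be its inverse, extended by zeros at the grounded node. The resistance between $u\ne v$ equals $B_{uu}+B_{vv}-2B_{uv}$ and is at least $1/(nw)$. Rescale and apply Theorem 4.3. ∎

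## 6. Conclusions

For Stieltjes matrices with planar graphs, a large class of matrix functions has sparse factorizations of nearly linear size, whether or not the entries decay. The factorizations can be computed in nearly linear time and give direct access to every entry. The role of decay is taken over by Theorem 2.3, which says that many nodes cannot act independently on three parts of a separator at once.

The analysis is asymptotic. We have not optimized the constants or the powers of the logarithm, we have not analyzed rounding errors, and we report no numerical experiments. The proof uses both planarity and the sign condition. It does not cover three-dimensional lattices, or functions such as spectral projectors that are singular inside the spectral interval. A nearly linear construction for Theorem 4.4 and a practical version of Algorithm 1 are natural next steps.

## Appendix A. Proofs of Lemmas 4.1, 4.2 and 5.1

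### A.1. Proof of Lemma 4.1

Replace each node $v$ of degree $d_v$ by a path of $m_v=\max\{d_v,1\}$ nodes. These inherit one edge each, in the cyclic order of the edges around $v$. The new graph is planar, has maximal degree at most three, and has at most $7n$ nodes.

Let $Q$ be the indicator matrix of the paths and $L$ their Laplacian. Let $E$ have the entries $a_{uv}$ on the inherited edges, and the diagonal entries $a_{vv}/m_v$ on the path of $v$. Then $Q^TEQ=A$ and $\|E\|_2\le2\kappa$. The kernel of $L$ is the range of $Q$, and its nonzero eigenvalues lie in $[n^{-2},4]$. Put

$$A'=E+KL,\qquad K=18\kappa^2n^4/\varepsilon .$$

In an orthonormal basis adapted to the range of $Q$, the leading block of $A'$ is $E_{11}\succeq I/n$. Its Schur complement $\Sigma$ satisfies

$$\Sigma\succeq(K/n^2-2\kappa-4\kappa^2n)I\succeq\frac{K}{2n^2}I.$$

So $A'$ is positive definite, and the block inversion formula gives

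$$\|(A')^{-1}-QA^{-1}Q^T\|_2\le(1+2\kappa n)^2\,\frac{2n^2}{K}\le\varepsilon .$$

Selecting one node from each path yields the required submatrix. Finally, $\|(A')^{-1}\|_2\le n+1$ and $\|A'\|_2\le2\kappa+4K$. ∎

### A.2. Proof of Lemma 4.2

We use two results on a connected weighted graph with $k$ nodes and $m$ edges. Each holds with probability at least $1-p$ and takes expected time $m\cdot\operatorname{polylog}(k/p)$.

- One can find a reweighted subgraph with $k\cdot\operatorname{polylog}(k/p)$ edges whose Laplacian is spectrally within a factor two of the given one [25].
- One can find a permuted $LDL^T$ factorization, with an expected number $m\cdot\operatorname{polylog}(k/p)$ of nonzeros, which is spectrally within a factor two of the Laplacian [18, Theorem 3.1].

Restarting overlong runs turns the expected bounds into worst-case bounds. A strictly diagonally dominant Stieltjes matrix arises from the Laplacian of a connected graph by grounding one node. Applying the two results in turn proves the lemma for such matrices.

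For general $T$ we find a diagonal scaling by continuation, as in [1]. Let $s_0$ be the smallest power of two with $s_0\ge4k\kappa$. Then $T+s_0I$ is strictly diagonally dominant. Go through the shifts $s=s_0,s_0/2,\dots,\frac12,0$. Consecutive matrices $T+sI$ are spectrally within a factor two.

With the preconditioner of the preceding shift, $O(\log(k\kappa))$ Richardson steps give a vector $x$ with $\|(T+sI)x-\mathbf 1\|_\infty\le\frac12$. Since $(T+sI)^{-1}$ is nonnegative and nonsingular, $x$ is positive. Hence $\operatorname{diag}(x)(T+sI)\operatorname{diag}(x)$ is a strictly diagonally dominant Stieltjes matrix. The first case now gives a preconditioner for $T+sI$. There are $O(\log(k\kappa))$ shifts, each costing $\widetilde O(k^2)$ operations. ∎

### A.3. Proof of Lemma 5.1

Put $u=z-\frac12$, $K=2(a+1)F\kappa^{a+1}/\varepsilon$ and

$$g(u)=f(u+\tfrac12)\,(1+u/K)^{-a-1}.$$

Then $|g(u)-f(z)|\le\varepsilon/2$ for $z\in[1,\kappa]$. Moreover, $|g(u)|\le F'/|1+u|$ for $\operatorname{Re}u\ge0$, where $F'=FK^{a+1}$.

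Let $m=\lceil\log_3(2F'/\varepsilon)\rceil$. Let $u_1,\dots,u_N$ be the points $2^{l-1}(1+i/m)$ with $0\le l\le\lceil\log_2\kappa\rceil$ and $0\le i<m$. The product

$$b(u)=\prod_{j=1}^N\frac{u-u_j}{u+u_j}$$

has modulus one on the imaginary axis. On $[\frac12,\kappa]$ we have $|b(u)|\le3^{-m}$, because at least $m$ nodes lie within a factor two of $u$.

Following the Hermite–Walsh interpolation formula [26], we integrate down the imaginary axis and define

$$g_N(u)=\frac1{2\pi\mathrm i}\int\frac{g(\zeta)}{\zeta-u}\Big(1-\frac{b(u)}{b(\zeta)}\Big)\,d\zeta .$$

As a function of $u$, the integrand is rational, vanishes at infinity, and has only simple poles at the points $-u_j$. Hence $g_N(u)=\sum_jc_j/(u+u_j)$. For $\operatorname{Re}u>0$, Cauchy's formula gives

$$g(u)-g_N(u)=\frac{b(u)}{2\pi\mathrm i}\int\frac{g(\zeta)}{b(\zeta)(\zeta-u)}\,d\zeta .$$

Since $\int_{\mathbb R}(\frac14+y^2)^{-1}dy=2\pi$, this has modulus at most $3^{-m}F'\le\varepsilon/2$ on $[\frac12,\kappa]$.

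The error also vanishes at each $u_j$. So the $c_j$ solve the real nonsingular Cauchy system $\sum_jc_j/(u_i+u_j)=g(u_i)$. Taking residues, and using $|u_i-u_j|\ge\max\{u_i,u_j\}/(2m)$ for $i\ne j$, we obtain

$$|c_j|\le2u_jF'\prod_{i\ne j}\frac{u_i+u_j}{|u_i-u_j|}\le4\kappa F'(4m)^N.$$

The assertion follows with $s_j=u_j-\frac12$. ∎
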